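\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Higher eigenvalue optimization on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximization of higher Laplace eigenvalues, normalized by area, on the two-dimensional torus. We first settle the existence problem for all eigenvalues of even index. In every conformal class and for every even $k\geq2$, no smooth metric maximizes the $k$-th eigenvalue, and the supremum $\Lambda_k$ equals $\Lambda_{k-1}+8\pi$. We next show that $\Lambda_k\leq 8\pi(k+1)$ for all $k$. This exceeds the value conjectured by Kao, Lai, and Osting by less than $4.7$, and it has the optimal coefficient of $k$. Both results follow from an inequality between the energy and the spectral index of a harmonic map from a torus to a sphere.
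\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the maximization of higher eigenvalues of the Laplacian on the torus. For a metric $g$ on a closed surface we denote the eigenvalues by $0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$, and we set $\bar\lambda_k(g)=\lambda_k(g)\mathrm{Area}(g)$. Every conformal class on the torus is represented by a flat torus $T=\C/\Gamma$. We write $\Lambda_k(T)$ for the supremum of $\bar\lambda_k$ over the smooth metrics in this conformal class, and $\Lambda_k^*=\sup_T\Lambda_k(T)$ for the supremum over all smooth metrics.

A theorem of N. Nadirashvili \cite{N} from 1996 gives $\Lambda_1^*=8\pi^2/\sqrt3$. By attaching a round sphere through a small neck, B. Colbois and A. El Soufi \cite{CE} showed that $\Lambda_k(T)\geq\Lambda_{k-1}(T)+8\pi$. On the basis of numerical work, C.-Y. Kao, R. Lai, and B. Osting \cite{KLO} conjectured that this gluing is optimal:
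\begin{equation}\label{eq:KLO}
   \Lambda_k^*=\Lambda_{k-1}^*+8\pi\quad\mbox{for all } k\geq2.
\end{equation}
The corresponding statement on the sphere is a theorem of M. Karpukhin, N. Nadirashvili, A. Penskoi, and I. Polterovich \cite{KNPP1}. It implies $\Lambda_k^*\leq16\pi k$ (see \cite{KNPP2}), which is the best earlier bound we know of that is valid for all $k$. The case $k=2$ of (\ref{eq:KLO}) is treated in a recent preprint of A. Pigazzini \cite{Pi}. In a fixed conformal class, upper bounds for $\Lambda_2(T)$ were given by M. Eddaoudi and A. Girouard \cite{EG} and by F. Kang \cite{Ka}, who also estimates $\Lambda_k(T)$ for degenerating $T$. As far as we know, it has been open whether gluing is optimal in every conformal class, even for $k=2$. We answer this for all even $k$.

\begin{theorem}\label{theorem:even}
Let $k\geq2$ be even. For every conformal class $T$ on the torus,
\[
   \Lambda_k(T)=\Lambda_{k-1}(T)+8\pi,
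\]
and no smooth metric attains $\Lambda_k(T)$. In particular $\Lambda_k^*=\Lambda_{k-1}^*+8\pi$, and no smooth metric attains $\Lambda_k^*$.
\end{theorem}

We do not prove (\ref{eq:KLO}) for odd $k\geq3$. We do show that the total amount by which it can fail, summed over all $k$, is at most $16\pi-8\pi^2/\sqrt3<4.7$.

\begin{theorem}\label{theorem:bound}
For every $k\geq1$,
\[
   \frac{8\pi^2}{\sqrt3}+8\pi(k-1)\leq\Lambda_k^*\leq8\pi(k+1).
\]
\end{theorem}

The strategy comes from the work of A. Fraser and R. Schoen \cite{FS} on higher Steklov eigenvalues. A degeneration to a disjoint union bounds the supremum from below. A maximizing metric would give a harmonic map by $k$-th eigenfunctions, and one shows that no such map is as good as the degeneration. For the disk this last step is supplied in \cite{FS} by a uniqueness theorem for free boundary minimal disks. Harmonic tori are far from unique, and we use the following inequality in its place. For a harmonic map $\Phi:T\to\Sp^n$, let $E(\Phi)=\int_T|d\Phi|^2$. The {\em spectral index} $N(\Phi)$ is the index of the quadratic form $\int_T(|du|^2-|d\Phi|^2u^2)$.

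\begin{theorem}\label{theorem:energy}
Every nonconstant harmonic map $\Phi:T\to\Sp^n$ satisfies
\[
   E(\Phi)\leq16\pi\left\lceil\frac{N(\Phi)}2\right\rceil.
\]
\end{theorem}

The bound is sharp for each even value of $N(\Phi)$ (Remark \ref{remark:sharp}). When $|d\Phi|$ is constant, $N(\Phi)$ counts lattice points in a disk, and the inequality is the theorem of Minkowski and van der Corput for that disk.

In Section 2 we prove Theorem \ref{theorem:energy} for totally isotropic maps by counting holomorphic sections, in the spirit of N. Ejiri's work \cite{E} on the sphere.

In Section 3 we attach to every other harmonic map a bordered Riemann surface $X$ with an involution, and we bound $N(\Phi)$ from below by counting poles on $X$. This surface is one half of the spectral curve, which goes back to N. Hitchin \cite{H}. Its relation to the Fermi curve of $\Delta+|d\Phi|^2$ is studied by I. Krichever and N. Nekrasov \cite{KN}. We make no genericity assumption, so we prove the properties that we need.

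In Section 4 we use $X$ to replace $|d\Phi|^2$ by an {\em even} potential with the same integral, whose index on even functions is at most $\lceil N(\Phi)/2\rceil$. This problem descends to the sphere $T/\{\pm1\}$, where \cite{KNPP1} applies. The potential is of the type introduced by A. Veselov and S. Novikov \cite{VN} and extended in \cite{IKN}, and we construct it with Hardy spaces as in G. Segal and G. Wilson \cite{SW}. The new points are the two index estimates and the use of this construction as a symmetrization.

Finally, in Section 5 we deduce Theorems \ref{theorem:even} and \ref{theorem:bound}.

\section{Totally isotropic maps}\label{section:isotropic}

We use the following notation throughout. Let $\p=\p/\p z$ and $\pb=\p/\p\bar z$. Integrals over $T$ are taken with respect to Lebesgue measure, and a dot denotes the complex bilinear product on $\C^{n+1}$. For a real function $v$ we set
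\[
   q_v(u)=\int_T\left(|\pb u|^2-v|u|^2\right)=\frac14\int_T\left(|du|^2-4v|u|^2\right).
\]
Given a nonconstant harmonic map $\Phi$, let $\gamma=\p\Phi$ and $v=|\gamma|^2$. Then $E(\Phi)=4\int_Tv$, and $N(\Phi)\geq1$ is the index of the Hermitian form $q_v$. Let $\nabla$ be the induced connection on $\Phi^\perp\subset T\times\C^{n+1}$. The harmonic map equation and the curvature of the sphere give
\begin{equation}\label{eq:curvature}
   \nabla_{\bar z}\gamma=0,\qquad\nabla_z\bar\gamma=0,\qquad
   [\nabla_z,\nabla_{\bar z}]\eta=(\eta\cdot\bar\gamma)\gamma-(\eta\cdot\gamma)\bar\gamma.
\end{equation}

The map $\Phi$ is {\em totally isotropic} if $\p^i\Phi\cdot\p^l\Phi=0$ whenever $i+l\geq1$. We recall the structure of such maps (\cite{C}, \cite{EW}). For some $m\geq1$ the image lies in a great sphere $\Sp^{2m}$, and there is an orthogonal splitting
\[
   T\times\C^{2m+1}=\bar Z\oplus L_0\oplus Z,\qquad L_0=\C\Phi,\qquad Z=L_1\oplus\cdots\oplus L_m.
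\]
Here the $L_i$ are line bundles, and $L_1\oplus\cdots\oplus L_i$ is generically spanned by $\p\Phi,\ldots,\p^i\Phi$. The operator $\p$ takes sections of $L_i$ to sections of $L_i\oplus L_{i+1}$, where $L_{m+1}=0$. For $i\geq1$ the operator $\pb$ takes them to sections of $L_{i-1}\oplus L_i$. For the induced connections, the maps $b_i:L_{i-1}\to L_i$ defined by $\p$ are holomorphic and not identically zero.

\begin{proposition}\label{prop:isotropic}
If $\Phi$ is totally isotropic, then
\[
   E(\Phi)\leq\max\{8\pi N(\Phi),16\pi\}.
\]
\end{proposition}

\begin{proof}
Let $d_i=\deg L_i$, so that $0=d_0\leq d_1\leq\cdots\leq d_m$. The subbundle $Z\subset\Phi^\perp$ is parallel, and by (\ref{eq:curvature}) the trace of $[\nabla_z,\nabla_{\bar z}]$ on $Z$ is $v$. Hence
\[
   d:=\deg Z=d_1+\cdots+d_m=\frac1\pi\int_Tv=\frac{E(\Phi)}{4\pi}.
\]
As a real bundle $Z$ is isomorphic to $\Phi^*T\Sp^{2m}$, which is stably trivial. Therefore $d$ is even.

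The subbundle $\bar Z$ of the trivial bundle is holomorphic, and the quotient has degree $d$. By Riemann--Roch, the quotient has at least $d$ independent holomorphic sections. We represent such a section as $s=u\Phi+\xi$ with $\xi\in Z$ and $\pb s\in\bar Z$. Then
\[
   \pb s=u\bar\gamma,\qquad\p s=(\p u)\Phi+(u\gamma+\p\xi),\qquad u\gamma+\p\xi\in Z.
\]
Since $\p s$ and $\pb s$ have the same $L^2$ norm, $q_v(u)=-\|u\gamma+\p\xi\|^2$. Thus $N(\Phi)\geq d-r$, where $r$ is the dimension of the space of holomorphic sections with $\p s\in L_0$. It suffices to show that $r\leq d/2$ or $d\leq4$.

The components $s_i\in L_i$ of a section in this space satisfy
\[
   \nabla_{\bar z}s_m=0,\qquad\nabla_zs_i=-b_is_{i-1}\quad(1\leq i\leq m).
\]
Hence $s$ is determined by $s_m$, and the $s_m$ form an $r$-dimensional space $W\subset H^0(L_m)$. Let $R=\sum r_xx$ be the divisor of $b_m$, which has degree $d_m-d_{m-1}$. Near a point $x$ of $R$, choose a holomorphic frame of $L_m$ whose connection coefficient $\theta$ satisfies $\p^i\theta(x)=0$ for $i<r_x$. In this frame, the equation $\nabla_zs_m=-b_ms_{m-1}$ shows that every $f\in W$ satisfies
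\begin{equation}\label{eq:jets}
   f^{(i)}(x)=0\quad\mbox{for }1\leq i\leq r_x.
\end{equation}

The span $W^2\subset H^0(L_m^2)$ of the products of two elements of $W$ satisfies the same $\deg R$ conditions. These depend only on the restriction of a section to the divisor $R'=\sum(r_x+1)x$. The restriction map has cokernel $H^1(L_m^2(-R'))$, whose dimension we denote by $\epsilon$. Since $\deg R'\leq2\deg R\leq2d_m$, we have $\epsilon\leq1$. Moreover, $\epsilon=1$ is possible only if $R$ consists of $d_m$ distinct points. We obtain
\[
   \dim W^2\leq2d_m-\deg R+\epsilon=d_m+d_{m-1}+\epsilon\leq d+\epsilon.
\]
On the other hand, if $A_x$ is the set of the $r$ vanishing orders of $W$ at any point $x$, then $\dim W^2\geq|A_x+A_x|\geq2r-1$.

Suppose that $r>d/2$. Since $d$ is even, we must have $\epsilon=1$, $d=2r-2$, and $|A_x+A_x|=2r-1$ for every $x$. The last equality forces $A_x$ to be an arithmetic progression. At a point of $R$ this progression omits $1$ by (\ref{eq:jets}), so its first term or its difference is at least $2$. The Wronskian of $W$ therefore vanishes to order at least $\min\{2r,r(r-1)/2\}$ at each of $d_m$ points. It is a nonzero section of a line bundle of degree $rd_m$. Hence $r\leq3$ and $d\leq4$.
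\end{proof}

\section{The spectral curve and the index}\label{section:curve}

In this section we treat the maps which are not totally isotropic. Every character $\chi\in\mathrm{Hom}(\Gamma,\C^*)$ can be written
\[
   \chi(\omega)=e^{\alpha\omega+\beta\bar\omega}.
\]
We call $(\alpha,\beta)$ a {\em branch} of $\chi$. The other branches are $(\alpha-\bar\nu,\beta+\nu)$, where $\nu$ runs over the lattice $\Gamma^*$ of those $\nu$ for which $e^{\nu\bar z-\bar\nu z}$ is $\Gamma$-periodic. Thus the class $[\beta]\in T^*=\C/\Gamma^*$ and the number $w=\alpha+\bar\beta$ are well defined. We have $|\chi(\omega)|=e^{\mathrm{Re}(w\omega)}$, so $\chi$ is unitary exactly when $w=0$. Holomorphic maps on a compact bordered surface are understood to extend across the boundary.

\begin{definition}\label{def:data}
A {\em spectral surface of mean} $c>0$ consists of a compact connected Riemann surface $X$ with nonempty analytic boundary, a holomorphic involution $\sigma$ with no fixed points on $\p X$, a fixed point $P$, and a holomorphic map $\chi:X\setminus\{P\}\to\mathrm{Hom}(\Gamma,\C^*)$ such that:
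\begin{enumerate}
\item[(i)] $\chi\circ\sigma=\chi^{-1}$, and $\chi$ is unitary on $\p X$;
\item[(ii)] near $P$ there are a coordinate $t$ with $t\circ\sigma=-t$ and a holomorphic branch with $\alpha=1/t$ and $\beta=-ct+O(t^3)$.
\end{enumerate}
\end{definition}

By (ii) and connectedness, neither $\alpha$ nor $\beta$ is locally constant. At each of the finitely many points $Q\neq P$ with $[\beta](Q)=0$, take the branch with $\beta(Q)=0$ and set
\[
   p(Q)=\max\{\ord_Q\beta-\ord_Q\alpha,\,0\}.
\]
This is the order of the pole of $\alpha/\beta$. Let $S$ be the set where $p(Q)>0$, and let $p(X)=\sum_{Q\in S}p(Q)$. Since $|\alpha|=|\beta|$ on $\p X$, the set $S$ lies in the interior.

Clearly $p(\sigma Q)=p(Q)$. If $Q\neq P$ is a fixed point, then $\chi(Q)^2=1$, so $\chi(Q)$ is unitary. If in addition $\beta(Q)=0$, then $\alpha(Q)=0$, so $\alpha$ and $\beta$ are both odd near $Q$ and $\alpha/\beta$ is even. It follows that {\em $p(X)$ is an even integer}.

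The goal of this section is the following result.

\begin{proposition}\label{prop:curve}
If $\Phi$ is not totally isotropic, then there is a spectral surface $X$ of mean $c=|T|^{-1}\int_Tv$ such that $N(\Phi)\geq p(X)+1$.
\end{proposition}

\subsection{Preliminaries}
We begin with a source of negative directions for $q_v$. Let $L$ be a flat unitary line bundle on $T$. A {\em chain} with values in $L$ is a sequence $s=(u_i,\eta_i)_{i\geq0}$ of smooth sections of $L\oplus(\Phi^\perp\otimes L)$ such that $u_i\to0$ in $W^{1,2}$ and
\[
   \pb u_i=\eta_i\cdot\bar\gamma,\qquad\nabla_{\bar z}\eta_i=-u_{i+1}\bar\gamma.
\]
For a chain $s$ we define
\[
   \delta s=(\nabla_z\eta_i+u_i\gamma,\ \p u_{i+1}-\eta_i\cdot\gamma)_{i\geq0},\qquad
   \tau s=(\eta_i,u_{i+1})_{i\geq0}.
\]

\begin{lemma}\label{lemma:chain}
Every chain satisfies $q_v(u_0)=-\|\delta s\|^2$, where $\|\delta s\|^2$ is the sum of the squared $L^2$ norms of the entries. Hence the index of $q_v$ on sections of $L$ is at least $\dim\delta(\mathcal S)$ for every vector space $\mathcal S$ of chains.
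\end{lemma}

\begin{proof}
Write $u=u_i$, $u'=u_{i+1}$, and $\eta=\eta_i$. Integration by parts and (\ref{eq:curvature}) give
\begin{align*}
   \|\nabla_z\eta\|^2&=\int_Tv|u'|^2+\|\pb u\|^2-\|\eta\cdot\gamma\|^2,\\
   \langle\nabla_z\eta,u\gamma\rangle&=\int_T\p(\eta\cdot\bar\gamma)\,\bar u=-\|\pb u\|^2,\\
   \langle\eta\cdot\gamma,\p u'\rangle&=-\int_T\pb(\eta\cdot\gamma)\,\bar u'=\int_Tv|u'|^2.
\end{align*}
Since $\|\p u'\|=\|\pb u'\|$, these combine to give
\[
   \|\nabla_z\eta+u\gamma\|^2+\|\p u'-\eta\cdot\gamma\|^2=q_v(u')-q_v(u).
\]
Summing over $i$ proves the lemma.
\end{proof}

For $\mu\in\C^*$, consider the following system on $\C$ for a function $U$ and a section $Y$ of $\Phi^\perp$:
\begin{equation}\label{eq:flat}
   \pb U=Y\cdot\bar\gamma,\quad\nabla_{\bar z}Y=-\mu U\bar\gamma,\quad
   \nabla_zY=-U\gamma,\quad\mu\,\p U=Y\cdot\gamma.
\end{equation}
By (\ref{eq:curvature}) its solutions are the parallel sections of a flat connection on $\C\oplus\Phi^\perp$. They satisfy $\p\pb U+vU=0$. The holonomy matrices $H_\omega(\mu)$, $\omega\in\Gamma$, commute and are holomorphic in $\mu$.

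Differentiation shows that along a solution, $\mu U^2+Y\cdot Y$ is constant. So is $|U|^2+|Y|^2$ if $|\mu|=1$, and so is $U\Phi+Y$ if $\mu=1$. Thus the set of joint eigenvalues $\chi$ of the holonomy is invariant under inversion, the holonomy is unitary for $|\mu|=1$, and it is trivial for $\mu=1$. By Gronwall's inequality, the joint eigenvalues satisfy
\begin{equation}\label{eq:growth}
   |w|\leq C/|\mu|\quad\mbox{for }0<|\mu|<2.
\end{equation}

\begin{lemma}\label{lemma:nontrivial}
If $\Phi$ is not totally isotropic, then for some $\mu$ with $|\mu|=1$ there is a joint eigenvalue $\chi\neq1$.
\end{lemma}

\begin{proof}
Let $c_i=\gamma\cdot\nabla_z^i\gamma$. If all $c_i$ vanish, then by induction $\nabla_z^i\gamma=\p^{i+1}\Phi$ and $\Phi$ is totally isotropic. So let $i_0$ be the first index with $c_{i_0}\not\equiv0$, and fix $z_0$ with $c_{i_0}(z_0)\neq0$. Let $(U,Y)$ solve (\ref{eq:flat}) with value $(1,0)$ at $z_0$. The last two equations give
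\[
   \mu\,\p^{i+1}U=Y\cdot\nabla_z^i\gamma-\sum_{l=i_0}^{i-1}\p^{i-1-l}(c_lU).
\]
Put $M=i_0+2$. By induction $\p^iU(z_0)$ is a polynomial in $1/\mu$ of degree at most $i/M$, and for $i=lM$ its leading term is $(-c_{i_0}(z_0)/\mu)^l$. Hence these functions of $\mu$ span an infinite dimensional space on the unit circle.

If the lemma were false, the holonomy would be trivial for $|\mu|=1$. Then $U$ would lie in the kernel of $\p\pb+v$ on $T$ for all such $\mu$. This kernel is finite dimensional, which is a contradiction.
\end{proof}

Let $\mathcal C$ be the set of pairs $(\mu,\chi)$ such that $0<|\mu|<2$ and $\chi$ is a joint eigenvalue at $\mu$. For each such pair, (\ref{eq:flat}) has a nonzero solution with multiplier $\chi$.

\begin{lemma}\label{lemma:valence}
Let $(\mu_l,\chi_l)$, $1\leq l\leq r$, be distinct points of $\mathcal C$ with $|\mu_l|<1$, with $w_l\neq0$, and with the same class $[\beta]$. Let $(U_l,Y_l)$ be corresponding nonzero solutions. Then the functions $e^{-w_lz}U_l$ are linearly independent, and $r\leq C_0$ for a constant $C_0$ depending only on $\Gamma$ and $\max v$.
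\end{lemma}

\begin{proof}
The sequences $s_l=(\mu_l^ie^{-w_lz}(U_l,Y_l))_{i\geq0}$ are chains with values in the flat bundle $L$ with multiplier $e^{\beta\bar\omega-\bar\beta\omega}$, and $\delta s_l=-w_l\tau s_l$. Given a linear relation among the $\delta s_l$, the dependence on $i$ separates the different values of $\mu$. For fixed $\mu$, parallel sections with distinct multipliers are independent at every point. Hence the $\delta s_l$ are independent.

By Lemma \ref{lemma:chain}, the sections $e^{-w_lz}U_l$ are then independent, and $q_v$ is negative definite on their span. By Fourier expansion, the index of $q_v$ on $L$ is at most the number of $\nu\in\Gamma^*$ with $|\beta+\nu|^2<\max v$. This number is bounded independently of $\beta$.
\end{proof}

\subsection{Construction of the spectral surface}
The set $\mathcal C$ is analytic. Joint eigenvalues vary continuously, so it is a curve without isolated points, and it projects properly to $\{0<|\mu|<2\}$ with at most $n+1$ sheets. Remove the component $\{\chi=1\}$ if it is present, and let $\Sigma$ be the normalization of the union of the other components. By Lemma \ref{lemma:nontrivial}, $\Sigma$ is not empty. Each component of $\Sigma$ has a point over $\mu=1$, where $\chi=1$, so $\chi$ is nonconstant on each component. The map $(\mu,\chi)\mapsto(\mu,\chi^{-1})$ induces an involution $\sigma$ of $\Sigma$.

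\smallskip
{\em Step 1: the circle $|\mu|=1$.} Near a point over this circle, choose a coordinate $t$ with $\mu=\mu_0\exp(it^e)$. The functions $i\log\chi(\omega)$ are real on both $\mathbb R$ and $e^{i\pi/e}\mathbb R$, so they are power series in $t^e$. Since $(\mu,\chi)$ is generically injective, $e=1$. Thus $\mu$ is a local coordinate. The point is not fixed by $\sigma$, since otherwise $\sigma$ would be the identity near it and $\chi$ would be locally constant.

\smallskip
{\em Step 2: the points over $\mu=0$.} The set $\{w=0\}$ has measure zero in $\Sigma$, and only countably many points of $\Sigma$ lie over singular points of $\mathcal C$. By Lemma \ref{lemma:valence}, the map $[\beta]$ takes almost every value at most $C_0$ times on $\{|\mu|<1\}$. Hence the image of this set under the proper map $(\mu,[\beta])$ is an analytic curve of finite area in $\{0<|\mu|<1\}\times T^*$. Bishop's theorem \cite{B} says that a curve of finite area, analytic in the complement of an analytic subset, has analytic closure. The closure therefore meets $\{0\}\times T^*$ in a finite set.

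It follows that for small $|\mu|$ we can choose a single valued branch with $\beta$ bounded. By (\ref{eq:growth}), $\alpha=O(1/|\mu|)$. Some linear combination of $\alpha$ and $\beta$ separates the points of a generic fiber of $\mu$. Its discriminant is meromorphic at $\mu=0$ and not identically zero. Thus $\Sigma$ is unramified over a small punctured disk. We fill in the finitely many punctures and let
\[
   X=\{|\mu|\leq1\}.
\]
This is a compact bordered surface to which $\sigma$ extends. At each added point $\beta$ is holomorphic and $\alpha$ is meromorphic.

Every component of $X$ contains a pole of $\alpha$. Otherwise $w$ would be harmonic on that component and zero on its boundary. Then $\alpha=-\bar\beta$, and $\chi$ would be constant.

\smallskip
{\em Step 3: the poles.} Write a solution of (\ref{eq:flat}) with multiplier $\chi$ as $e^{\alpha z+\beta\bar z}(u,\eta)$, where $(u,\eta)$ is periodic. The system becomes
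\begin{equation}\label{eq:periodic}
\begin{aligned}
   (\pb+\beta)u&=\eta\cdot\bar\gamma,&\qquad(\nabla_{\bar z}+\beta)\eta&=-\mu u\bar\gamma,\\
   (\nabla_z+\alpha)\eta&=-u\gamma,&\mu(\p+\alpha)u&=\eta\cdot\gamma,
\end{aligned}
\end{equation}
and it implies
\begin{equation}\label{eq:scalar}
   (\p+\alpha)(\pb+\beta)u+vu=0.
\end{equation}
Choose $\alpha_l\to\infty$ staying a fixed distance away from the lattice $\overline{\Gamma^*}$. The operators $K_l=(\p+\alpha_l)^{-1}v$ on $L^2(T)$ are uniformly bounded and tend to zero strongly.

Let $P$ be a pole of $\alpha$. For large $l$ there are points $Q_l\to P$ with $\alpha(Q_l)=\alpha_l$. The corresponding $u_l$ is nonzero by Lemma \ref{lemma:valence}, and we normalize it in $L^2$. By (\ref{eq:scalar}),
\[
   (\pb+K_l)u_l=-\beta(Q_l)u_l.
\]
So $u_l$ is bounded in $W^{1,2}$, and a subsequence converges in $L^2$ to a nonzero solution of $(\pb+\beta(P))u=0$. Hence $\beta(P)\in\Gamma^*$. At every pole we now choose the branch with $\beta(P)=0$ and repeat the argument. The limit $u$ is then a nonzero constant. Integrating (\ref{eq:scalar}) gives $\alpha_l\beta(Q_l)\int_Tu_l=-\int_Tvu_l$. Therefore the meromorphic function $\alpha\beta$ has the value $-c$ at $P$.

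Suppose that there are two poles, or a multiple pole. For generic large $\alpha_l$ we then obtain two distinct points of $\mathcal C$ with $\alpha=\alpha_l$ and with $\beta$ small. Since $(\pb-\zeta)^{-1}$ is compact, $K_l(\pb-\zeta)^{-1}\to0$ in norm, uniformly for $\zeta$ on a small circle about $0$. The Riesz projections of $\pb+K_l$ for this circle thus converge in norm to that of $\pb$, which has rank one. For large $l$ the two points therefore have the same $\beta$ and proportional $u$. This contradicts Lemma \ref{lemma:valence}.

Hence there is exactly one pole $P$, and it is simple. In particular $X$ is connected and $\sigma P=P$. The chosen branch is odd under $\sigma$ because $\beta(P)=0$. With $t=1/\alpha$, we see that $X$ is a spectral surface of mean $c$.

\subsection{Proof of the lower bound for the index}
\begin{proof}[Proof of Proposition \ref{prop:curve}]
It remains to show that $N(\Phi)\geq p(X)+1$, and we may assume $S\neq\emptyset$. Near each $Q\in S$ we use the branch with $\beta(Q)=0$.

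We first choose a nonzero holomorphic germ at $Q$ of solutions $(u,\eta)$ of (\ref{eq:periodic}). The first two equations are elliptic, even when $\mu=0$. So (\ref{eq:periodic}) defines a holomorphic family of operators $W^{1,2}\to L^2$ with closed range and finite dimensional kernel. Solving on a complement of the kernel at $Q$ reduces the system to a holomorphic family of linear maps on that kernel. These maps are not injective when $\mu\neq0$, so Cramer's rule gives the required germ. By elliptic regularity it is holomorphic with values in smooth sections.

Let $\cO=\bigoplus_{Q\in S}\cO_{X,Q}$, and let $\mathcal R\subset\cO$ be the ring of germs which are holomorphic functions of $(\mu,\alpha,\beta)$. On a union of small disks about the points of $S$, the map $(\mu,\alpha,\beta)$ is finite and generically injective, so it is the normalization of its image. Hence $\mathcal R$ contains an ideal of $\cO$ of finite codimension, namely the conductor.

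Let $\cM\subset\cO$ be the $\mathcal R$-module generated by the components of $(u(z),\eta(z))$ for all $z\in T$. At each $Q$ some generator is nonzero, so $\cM$ also contains an ideal of $\cO$ of finite codimension. Multiplication by $\alpha$ or by $\beta$ is injective, and it has the same index on $\cM$ as on $\cO$. Thus
\[
   \dim\cM/\beta\cM-\dim\cM/\alpha\cM=\sum_{Q\in S}(\ord_Q\beta-\ord_Q\alpha)=p(X).
\]
In particular, multiplication by $\alpha$ on $\cM/\beta\cM$ has rank at least $p(X)$.

A linear functional $\ell$ on $\cM/\beta\cM$ is given by a finite combination of derivatives at the points of $S$, where $|\mu|<1$. By (\ref{eq:periodic}), the sequence
\[
   s_\ell=\big(\ell(\mu^iu),\ell(\mu^i\eta)\big)_{i\geq0}
\]
is a chain with values in the trivial bundle, and
\begin{equation}\label{eq:delta}
   \delta s_\ell=-\tau s_{\alpha\ell},\qquad\mbox{where }(\alpha\ell)(g)=\ell(\alpha g).
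\end{equation}
We also have the chain $\mathbf 1$ with $u_0=1$ and all other entries zero. For it, $\delta\mathbf 1=(\gamma,0,0,\ldots)$. Observe that
\begin{equation}\label{eq:constant}
   \delta\mathbf 1\neq\tau s\quad\mbox{for every chain }s,
\end{equation}
because $\eta_0=\gamma$ would give $\pb u_0=v$, whereas $\int_Tv>0$.

We claim that $\ell\mapsto\tau s_\ell$ is injective. If $\tau s_\ell=0$, then $s_\ell$ is a constant multiple of $\mathbf 1$. By (\ref{eq:delta}) and (\ref{eq:constant}), $s_\ell=0$ and $\tau s_{\alpha\ell}=0$. By induction, $\ell$ annihilates the product of each generator with every polynomial in $\mu$ and $\alpha$. It also annihilates $\beta\cM$. Every element of $\mathcal R$ agrees with a polynomial in $\mu,\alpha,\beta$ to any prescribed order along $S$, so $\ell=0$.

By (\ref{eq:delta}) and the claim, the $\delta s_\ell$ span a space of dimension at least $p(X)$. By (\ref{eq:constant}) this space does not contain $\delta\mathbf 1$. Lemma \ref{lemma:chain} now gives $N(\Phi)\geq p(X)+1$.
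\end{proof}

\section{Symmetrization of the potential}\label{section:symmetrization}

In this section we start from a spectral surface and construct a potential which is invariant under $z\mapsto-z$.

\begin{proposition}\label{prop:even}
Let $X$ be a spectral surface of mean $c$. There is a smooth even function $\hat v\geq0$ on $T$ with mean value $c$ such that the index of $q_{\hat v}$ on even functions is at most $1+p(X)/2$.
\end{proposition}

\subsection{Construction of the potential}
Let $F$ be the finite set of fixed points of $\sigma$ other than $P$. On an open Riemann surface one can prescribe the divisor of a meromorphic $1$-form and the principal parts of a meromorphic function. Applying the first fact to a neighborhood of $X/\sigma$, we obtain a $\sigma$-invariant $1$-form $\Omega$ on $X$ which has simple poles at the points of $F\cup\{P\}$, no other poles, and no zeros. We normalize its residue at $P$ to be $1$, and denote its residue at $Q\in F$ by $r_Q$. By the second fact there is a meromorphic function $f$ with $f\circ\sigma=-f$, whose only pole is at $P$, and with $f=1/t+O(t)$ there.

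Let $H$ be the $L^2$ space of the measure on $\p X\cup F$ which equals $|\Omega|/2\pi$ on $\p X$ and has mass $|r_Q|$ at $Q\in F$. On $H$ we have the symmetric bilinear form
\[
   B(g,h)=\frac1{2\pi i}\int_{\p X}g\,(h\circ\sigma)\,\Omega-\sum_{Q\in F}r_Q\,g(Q)h(Q).
\]
We can write $B(g,h)=\langle g,Jh\rangle$, where $Jh=\overline{\theta\,(h\circ\sigma)}$ for a $\sigma$-invariant function $\theta$ of modulus one. The map $J$ is an antiunitary involution.

Let $\cH$ be the Hardy space of holomorphic functions in the interior of $X$ which have bounded $L^2$ norms on curves parallel to the boundary. Taking boundary values and values on $F$, we regard $\cH$ as a closed subspace of $H$. Let $\cH^0\subset\cH$ consist of the functions which vanish at $P$. By the residue theorem,
\begin{equation}\label{eq:residue}
   B(g,h)=g(P)h(P)\quad\mbox{for }g,h\in\cH.
\end{equation}

Conversely, suppose that $h\in H$ and $B(g,h)=0$ for all $g\in\cH^0$. If $g$ is also required to vanish on $F$, then the forms $g\Omega$ include all holomorphic $1$-forms on $X$. A function in $L^2(\p X)$ which annihilates all of these is the boundary value of a Hardy function \cite{R}. So $h|_{\p X}$ extends to some $\tilde h\in\cH$. By (\ref{eq:residue}), $\sum_Fr_Qg(Q)(\tilde h(Q)-h(Q))=0$ for all $g\in\cH^0$, and hence $h=\tilde h$ on $F$. Thus the $B$-annihilator of $\cH^0$ is exactly $\cH$.

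For $z\in\C$ set $\cV_z=e^{zf}\cH$ and $\cV_z^0=e^{zf}\cH^0$. Since $f$ is odd, multiplication by $e^{zf}$ preserves $B$. It follows that $\cV_z^\perp=J\cV_z^0$, and we have an orthogonal decomposition
\[
   H=\cV_z^0\oplus\C\Psi(z)\oplus J\cV_z^0,
\]
where $\Psi(z)\in\cV_z$ is normalized by $(e^{-zf}\Psi(z))(P)=1$. The middle line is $J$-invariant, and $B(\Psi,\Psi)=1$ by (\ref{eq:residue}). Therefore
\[
   J\Psi=\Psi,\qquad\|\Psi\|=1.
\]
The map $\Psi:\C\to H$ is smooth, because $e^{zf}$ is a smooth family of invertible operators.

For $\omega\in\Gamma$, the function $\chi(\omega)e^{-\omega f}$ is holomorphic and nowhere zero on $X$, and it equals $1$ at $P$. Multiplication by $\chi(\omega)$ and composition with $\sigma$ are unitary on $H$. Writing $\Psi(z,Q)$ for the value of $\Psi(z)$ at $Q$, we conclude that
\begin{equation}\label{eq:symmetry}
   \Psi(z+\omega)=\chi(\omega)\Psi(z),\qquad\Psi(-z,\sigma Q)=\Psi(z,Q).
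\end{equation}
The normalization gives $\pb\Psi\in\cV_z^0$, and hence
\begin{equation}\label{eq:orthogonal}
   \p\Psi=J\pb\Psi\perp\cV_z.
\end{equation}

We define
\[
   \hat v=\|\p\Psi\|^2=B(\p\Psi,\pb\Psi).
\]
By (\ref{eq:symmetry}) this is a smooth, even, nonnegative function on $T$. Near $P$ we can expand $\Psi=e^{z/t}(1+a(z)t+O(t^2))$, and the residue theorem gives $\hat v=-\pb a$. By (\ref{eq:symmetry}) and Definition \ref{def:data}(ii), $a(z)+c\bar z$ is periodic. So $\hat v$ has mean value $c$.

\subsection{The estimate for even functions}
\begin{proof}[Proof of Proposition \ref{prop:even}]
Let $u$ be a smooth even function on $T$, and set $\phi(z,Q)=\Psi(z,Q)\,\pb u(z)$. Let $\Pi$ be a fundamental parallelogram for $\Gamma$. For fixed $Q$, the function $\phi$ has multiplier $\chi(Q)$. It therefore has a Fourier expansion over the branches of $\chi(Q)$,
\[
   \phi=\sum_{(\alpha,\beta)}I_{\alpha,\beta}\,e^{\alpha z+\beta\bar z},\qquad
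   I_{\alpha,\beta}=\frac1{|T|}\int_Te^{-\alpha z-\beta\bar z}\phi.
\]
Along a local branch the coefficient is holomorphic in $Q$, and (\ref{eq:symmetry}) gives
\begin{equation}\label{eq:odd}
   I_{-\alpha,-\beta}(\sigma Q)=-I_{\alpha,\beta}(Q).
\end{equation}
We apply the Beurling transform $\p\pb^{-1}$ for each $Q$, and define
\[
   \psi=\sum_{(\alpha,\beta)}\frac\alpha\beta\,I_{\alpha,\beta}\,e^{\alpha z+\beta\bar z}.
\]
As a bounded operator on $L^2(\Pi)$, this transform is meromorphic in $Q\in X\setminus\{P\}$, with poles only in $S$. It is holomorphic across $\p X$ and unitary on $\p X$.

We impose two kinds of linear conditions on $u$.
\begin{enumerate}
\item[(a)] At each $Q\in S$, the coefficient of the branch with $\beta(Q)=0$ vanishes to order at least $p(Q)$.
\item[(b)] For the branch of Definition \ref{def:data}(ii), the value of $I_{\alpha,\beta}/\beta$ at $P$ is the mean value of $u$.
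\end{enumerate}
The coefficient in (b) is holomorphic and odd in $t$, so (b) makes sense and is a single condition. By (\ref{eq:odd}), the conditions (a) at $Q$ and at $\sigma Q$ are the same. At a fixed point the coefficient is odd, so only $p(Q)/2$ conditions are needed there. In all we have at most $1+p(X)/2$ conditions. It suffices to show that they imply $q_{\hat v}(u)\geq0$.

By (a), $\psi$ is holomorphic in the interior of $X\setminus\{P\}$. Near $P$ we use the branch in (b). The periodic function $e^{-\alpha z-\beta\bar z}\phi$ equals $\pb u+O(t)$, and the transform multiplies its Fourier mode $e^{\nu\bar z-\bar\nu z}$ by $(\alpha-\bar\nu)/(\beta+\nu)$. For $\nu\neq0$ this factor is $1/(t\nu)+O(1)$, uniformly in $\nu$. Using (b) for $\nu=0$, we obtain
\[
   e^{-\alpha z-\beta\bar z}\psi=\frac ut+O(1)\quad\mbox{in }L^2(\Pi).
\]
The function $e^{-\alpha z-\beta\bar z}u\,\p\Psi$ has the same principal part. Thus $e^{-zf}(\psi-u\,\p\Psi)$ is holomorphic at $P$, and it is a Hardy function on $X$ with values in $L^2(\Pi)$. The space of such functions is $L^2(\Pi;\cH)$. Hence
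\[
   \psi(z,\cdot)-u(z)\,\p\Psi(z)\in\cV_z\quad\mbox{for almost every }z.
\]
By (\ref{eq:orthogonal}) it follows that $\|\psi(z,\cdot)\|_H^2\geq\hat v(z)|u(z)|^2$.

On the other hand, $\|\psi(\cdot,Q)\|_{L^2(\Pi)}=\|\phi(\cdot,Q)\|_{L^2(\Pi)}$ for almost every $Q\in\p X$. At $Q\in F$ the character is unitary, so $|\alpha/\beta|=1$ for every branch with $\beta(Q)\neq0$. If there is a branch with $\beta(Q)=0$, then $(\alpha/\beta)I_{\alpha,\beta}$ is holomorphic and odd near $Q$, so it vanishes at $Q$. Hence $\|\psi(\cdot,Q)\|_{L^2(\Pi)}\leq\|\phi(\cdot,Q)\|_{L^2(\Pi)}$ on $F$. Integrating over $\p X\cup F$ and using $\|\Psi\|=1$, we conclude that
\[
   \int_T\hat v|u|^2\leq\int_\Pi\|\psi\|_H^2\leq\int_\Pi\|\phi\|_H^2=\int_T|\pb u|^2.\qedhere
\]
\end{proof}

\subsection{Proof of the energy bound}
The last ingredient is the sharp inequality on the sphere.

\begin{theorem}[\cite{KNPP1}]\label{theorem:sphere}
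Every smooth metric $g$ on $\Sp^2$ satisfies $\bar\lambda_j(g)\leq8\pi j$ for all $j\geq1$.
\end{theorem}

We use it in the following form.

\begin{lemma}\label{lemma:sphere}
Let $j\geq1$, and let $\rho\geq0$ be a smooth function on the round sphere. If the form $\int_{\Sp^2}(|dh|^2-\rho h^2)$ has index at most $j$, then $\int_{\Sp^2}\rho\leq8\pi j$.
\end{lemma}

\begin{proof}
Suppose that $\kappa=8\pi j/\int\rho<1$. Apply Theorem \ref{theorem:sphere} to the conformal factor $\rho+\epsilon$. It shows that $-\Delta-\kappa\rho$ has at least $j+1$ eigenvalues which are at most $\kappa\epsilon$. Letting $\epsilon\to0$, we find a space of dimension $j+1$ on which $\int|dh|^2\leq\kappa\int\rho h^2$. A nonzero $h$ in this space has $\int\rho h^2>0$, since otherwise it would be a constant which vanishes where $\rho>0$. So the index is at least $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:energy}]
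If $\Phi$ is totally isotropic, the result follows from Proposition \ref{prop:isotropic}. Otherwise let $X$ be given by Proposition \ref{prop:curve}, and set $j=1+p(X)/2$. This is an integer, and $N(\Phi)\geq2j-1$. Hence $j\leq\lceil N(\Phi)/2\rceil$. Let $\hat v$ be given by Proposition \ref{prop:even}, so that $4\int_T\hat v=E(\Phi)$.

The quotient map $\wp:T\to T/\{\pm1\}=\Sp^2$ is conformal and has degree two. Let $0\leq\zeta\leq1$ be a smooth even function which vanishes near the four branch points. Then $4\zeta\hat v\,dx\,dy=\wp^*(\rho\,dA)$ for a smooth function $\rho\geq0$. For every smooth $h$ on the sphere,
\[
   4q_{\hat v}(h\circ\wp)\leq2\int_{\Sp^2}(|dh|^2-\rho h^2).
\]
The form on the right therefore has index at most $j$, and Lemma \ref{lemma:sphere} gives $4\int_T\zeta\hat v=2\int_{\Sp^2}\rho\leq16\pi j$. Letting $\zeta$ increase to $1$, we obtain $E(\Phi)\leq16\pi j$.
\end{proof}

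\section{Higher Laplace eigenvalues for the torus}

We now compare harmonic maps with degenerating metrics, following the argument for the disk in \cite[Section 2]{FS}. We need two known results. The first gives lower bounds for the suprema.

\begin{theorem}[\cite{CE}, \cite{P1}]\label{theorem:gluing}
For every $T$ we have $\Lambda_1(T)>8\pi$, and $\Lambda_k(T)\geq\Lambda_{k-1}(T)+8\pi$ for $k\geq2$. In particular $\Lambda_k(T)>8\pi k$ for all $k\geq1$.
\end{theorem}

The second is the existence and characterization of maximizing metrics.

\begin{theorem}[\cite{EI}, \cite{P2}, \cite{KNPP2}]\label{theorem:existence}
Let $k\geq2$. Suppose that $\Lambda_k(T)$ is attained by a smooth metric, or that $\Lambda_k(T)>\Lambda_{k-1}(T)+8\pi$. Then there is a harmonic map $\Phi:T\to\Sp^n$ such that the possibly conical metric $|d\Phi|^2|dz|^2$ has $\lambda_k=1$ and area $\Lambda_k(T)$. In particular $N(\Phi)\leq k$ and $E(\Phi)=\Lambda_k(T)$.
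\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:even}]
Suppose that one of the two assertions about $\Lambda_k(T)$ fails. By Theorems \ref{theorem:gluing} and \ref{theorem:existence}, there is a harmonic map with $N(\Phi)\leq k$ and $E(\Phi)>8\pi k$. Since $k$ is even, Theorem \ref{theorem:energy} gives $E(\Phi)\leq8\pi k$, a contradiction.

The identity for $\Lambda_k^*$ follows by taking the supremum over $T$. A metric attaining $\Lambda_k^*$ would maximize in its conformal class, so there is no such metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:bound}]
The lower bound follows from Theorem \ref{theorem:gluing} and the value $\Lambda_1^*=8\pi^2/\sqrt3$ found in \cite{N}. We prove $\Lambda_k(T)\leq8\pi(k+1)$ by induction on $k$. It holds for $k=1$ because $8\pi^2/\sqrt3<16\pi$. Let $k\geq2$. If $\Lambda_k(T)=\Lambda_{k-1}(T)+8\pi$, we apply the inductive hypothesis. Otherwise Theorems \ref{theorem:existence} and \ref{theorem:energy} give $\Lambda_k(T)\leq16\pi\lceil k/2\rceil\leq8\pi(k+1)$.
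\end{proof}

\begin{remark}\label{remark:sharp}
Theorem \ref{theorem:energy} is sharp for every even index $2j$. Let $\mathrm{sn}$, $\mathrm{cn}$, $\mathrm{dn}$ be the Jacobi functions with parameter $m\in(0,1)$ and quarter period $K$. The map
\[
   \Phi=(\mathrm{dn}\,x\cos y,\ \mathrm{dn}\,x\sin y,\ \sqrt m\,\mathrm{sn}\,x)
\]
is harmonic on the rectangular torus with periods $4jK$ and $2\pi$, and $|d\Phi|^2=1+m-2m\,\mathrm{sn}^2x$. Since $\mathrm{dn}>0$, only functions of $x$ contribute to the index. Both $\mathrm{cn}$ and $\mathrm{sn}$ are eigenfunctions of $-\p_x^2-|d\Phi|^2$ with $2j$ zeros, and their eigenvalues are $-m$ and $0$. By Sturm's theorem $N(\Phi)=2j$, while $E(\Phi)\to16\pi j$ as $m\to1$.
\end{remark}

\begin{remark}
For odd index the inequality $E\leq8\pi N$ is false. The equilateral torus has $N=1$ and $E=8\pi^2/\sqrt3$. The map $e^{2ix}$ to the circle, on the flat torus whose frequency lattice is generated by $(1,0)$ and $(1/2,\sqrt{15}/2)$, has $N=3$ and $E=32\pi^2/\sqrt{15}>24\pi$. By the proofs above, the remaining cases of (\ref{eq:KLO}) would follow from a positive answer to the following question. Does every spectral surface of mean $c$ with $p(X)\geq2$ satisfy
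\[
   4c|T|\leq\frac{8\pi^2}{\sqrt3}+8\pi p(X)\,?
\]
Section \ref{section:symmetrization} proves this with $16\pi$ in place of $8\pi^2/\sqrt3$.
\end{remark}

\end{document}
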